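\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathbf T}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}\ }

\begin{document}
\begin{center}
\LARGE\bf The Bieberbach--de Branges inequalities\\ for multivalent functions
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip
{\bf Abstract.} Symmetrization on the unit circle is used to prove that for $p\ge3$ every $p$-valent function $z^p+b_{p+1}z^{p+1}+\dots$ in the unit disk satisfies $|b_n|\le\binom{n+p-1}{2p-1}$ for all $n$. This settles Goodman's conjecture for functions with a zero of order $p$ in every valence $p\ge 3$. The bound holds for areally mean $p$-valent functions as well. It follows from a sharp inequality for logarithmic coefficients, which requires only a condition on Dirichlet integrals. Under that condition the number $3$ cannot be lowered. Sharp distortion theorems for derivatives of all orders are obtained as corollaries.

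\section{Introduction}

A function $f(z)=\sum b_nz^n$, regular in the disk $U=\{z:|z|<1\}$, is called $p$-valent if it takes no value more than $p$ times. In 1948 Goodman [G1] conjectured that for such functions
\[
|b_n|\le\sum_{k=1}^p\frac{2k\,(n+p)!}{(p+k)!\,(p-k)!\,(n-p-1)!\,(n^2-k^2)}\,|b_k|,\qquad n>p. \tag{1.1}
\]
For $p=1$ this is the Bieberbach conjecture, proved by de Branges [dB]. Its direct counterpart in higher valence concerns the functions
\[
f(z)=z^p+b_{p+1}z^{p+1}+\dots, \tag{1.2}
\]
for which (1.1) becomes
\[
|b_n|\le\binom{n+p-1}{2p-1}. \tag{1.3}
\]
The right side is the $n$th coefficient of $K^p$, where $K(z)=z/(1-z)^2$.

Inequality (1.3) was proved for $n=p+1$ by Spencer [Sp1], [Sp2] and for $n=p+2$ by Jenkins [J]. Hayman's regularity theorem [H1] gives it for $n>n_0(f)$. It follows from de Branges' theorem when $f$ is the $p$th power of a univalent function ([T], see also [HH]). For (1.1) in other special classes see [GR], [LS], [Le] and the surveys [G2], [HL]. To our knowledge, for $p\ge2$ and $n\ge p+3$ inequality (1.3) has not been known for all $p$-valent functions (1.2). The difficulty is that $f^{1/p}$ need not be univalent, and then no Loewner chain is available.

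In the majorization principle of Dubinin and Vuorinen [DV, Theorem 4.3], $p$-valence enters through an inequality between Dirichlet integrals. We show that an inequality of this kind, for concentric circular condensers alone, controls all the coefficients. In Section 2 we prove the main theorem (Theorem 2.1). It contains (1.3) for all $p\ge3$ and all $n$, even for areally mean $p$-valent functions (Section 3). For $p=1$ the corresponding statement is false already for $n=3$ [Sp2]. The proof rests on an inequality of Milin's type (Theorem 4.1), which is established in Sections 4 and 5 without Loewner's equation or de Branges' theorem. Section 6 shows that the restriction $p\ge3$ is exact under our hypothesis. We do not settle (1.3) for $p=2$, where we obtain only an averaged form, nor (1.1) for arbitrary $b_1,\dots,b_{p-1}$.

The passage from logarithmic coefficients to Taylor coefficients is due to Lebedev and Milin [M]. The use of symmetric rearrangements of $\log|f|$ goes back to Baernstein [B]. The new step is to combine Milin's functional and the valence condition into a single functional which is monotone under rearrangement.

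We now give the definitions. Let $n(w,f)$ be the number of roots of $f(z)=w$ in $U$, and put
\[
\nu(R,f)=\frac1{2\pi}\int_0^{2\pi}n(Re^{i\varphi},f)\,d\varphi .
\]
The function $f$ is {\it circumferentially mean $p$-valent} if $\nu(R,f)\le p$ for all $R>0$. It is {\it areally mean $p$-valent} if $\int_0^R(\nu(\rho,f)-p)\rho\,d\rho\le0$ for all $R>0$ (see [H2]). A $p$-valent function has both properties. We denote by $\M$ the class of functions $F(z)=z+\dots$, regular in $U$, such that
\[
\int_0^R\bigl(\nu(\rho,F)-1\bigr)\frac{d\rho}{\rho}\le0\qquad\mbox{for all }R>0. \tag{1.4}
\]
Condition (1.4) says that, for small $r$, composition with $F$ does not increase the Dirichlet integral of the potential function of the condenser with plates $|w|\le r$ and $|w|\ge R$.

For small $\rho$ we have $\nu(\rho,F)\ge1$, and $\nu(\rho,F)\ge2$ if $F$ has a second zero. Hence a function $F\in\M$ vanishes only at the origin, and we may write
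\[
\log\frac{F(z)}z=2\sum_{k=1}^\infty\gamma_kz^k .
\]
The Koebe function $K$ belongs to $\M$ and has $\gamma_k=1/k$. If $F\in\M$ and $0<r<1$, then $F_r(z)=F(rz)/r$ belongs to $\M$, since $\nu(\rho,F_r)\le\nu(r\rho,F)$.

We write $[w^n]$ for the coefficient of $w^n$, and $d_n(\tau)=[w^n](1-w)^{-\tau}$. Let $\T=\mathbf R/2\pi\mathbf Z$ and $y(\theta)=2-2\cos\theta$. For real Lipschitz functions $a,b$ on $\T$, with Fourier coefficients $\hat a_k,\hat b_k$, we put
\[
\begin{aligned}
I(a,b)&=\sum_{k=1}^\infty k\,\mathrm{Re}\,\hat a_k\overline{\hat b_k}\\
&=\frac1{8\pi^2}\iint_{\T^2}\frac{(a(x)-a(x'))(b(x)-b(x'))}{y(x-x')}\,dx\,dx'.
\end{aligned} \tag{1.5}
\]
The second equality is Douglas' formula for the Dirichlet integral. We also need the Riesz rearrangement inequality on the circle [BT]. Let $q$ be a bounded even function on $\T$, nonincreasing on $[0,\pi]$, and let $E,E'\subset\T$ have measures $2\alpha,2\beta$. Then
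\[
\int_E\int_{E'}q(x-x')\,dx'dx\le\int_{-\alpha}^{\alpha}\int_{-\beta}^{\beta}q(x-x')\,dx'dx. \tag{1.6}
\]

\section{Coefficient theorem for multivalent functions}

\st{2.1. Theorem.} {\it Let $F\in\M$, let $\lambda\ge3$ be real, and let
$(F(z)/z)^\lambda=1+\sum_{m\ge1}a_mz^m$. Then
\[
|a_m|\le d_m(2\lambda),\qquad m=1,2,\dots. \tag{2.1}
\]
Equality holds for some $m$ if and only if $F(z)=z/(1-\eta z)^2$ with $|\eta|=1$.}

\st{Proof.} We use Theorem 4.1 and Lemma 4.3, whose proofs do not depend on this section. Put $\tau=2\lambda$ and $d_n=d_n(\tau)$. Since $\tau\ge6$, the numbers $d_n(\tau-6)$ are nonnegative, and $d_{m-k}=\sum_{j=k}^md_{m-j}(\tau-6)\,d_{j-k}(6)$. So Theorem 4.1 gives
\[
X_m:=\frac{\tau}{d_m}\sum_{k=1}^md_{m-k}\Bigl(k|\gamma_k|^2-\frac1k\Bigr)\le0. \tag{2.2}
\]
It remains to apply the Lebedev--Milin inequality $|a_m|^2\le d_m^2e^{X_m}$ [M]. We recall its proof, since we need the case of equality.

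Let $\Delta_n=d_0+\dots+d_n$, so that $\tau\Delta_n=(n+1)d_{n+1}=(n+\tau)d_n$. Put $a_0=1$ and
\[
t_n=\frac1{\Delta_{n-1}}\sum_{k=1}^nd_{n-k}(k^2|\gamma_k|^2-1),\qquad
\beta_n=\frac1{\Delta_n}\sum_{j=0}^n\frac{|a_j|^2}{d_j}.
\]
The recurrence $na_n=\tau\sum_{k=1}^nk\gamma_ka_{n-k}$ and the Cauchy--Schwarz inequality give $|a_n|^2\le d_n^2(1+t_n)\beta_{n-1}$. Hence $\beta_n\le\beta_{n-1}(1+\tau t_n/(n+\tau))$. As $\beta_0=1$,
\[
\frac{|a_m|^2}{d_m^2}\le(1+t_m)\prod_{n=1}^{m-1}\Bigl(1+\frac{\tau t_n}{n+\tau}\Bigr)
\le\exp\Bigl\{t_m+\sum_{n=1}^{m-1}\frac{\tau t_n}{n+\tau}\Bigr\}. \tag{2.3}
\]
The expression in braces equals $X_m$. Indeed, both are $t_1$ for $m=1$, and when $m$ is replaced by $m+1$ both increase by
\[
\frac1{\Delta_m}\sum_{k=1}^{m+1}(d_{m+1-k}-d_{m-k})(k^2|\gamma_k|^2-1),\qquad d_{-1}=0 .
\]
Thus (2.1) follows from (2.2) and (2.3).

The second inequality in (2.3) is strict unless $t_1=|\gamma_1|^2-1=0$. So equality in (2.1) forces $|\gamma_1|=1$, and then $F(z)=z/(1-\gamma_1z)^2$ by Lemma 4.3. The converse is clear. The theorem is proved.

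\section{Particular cases}

Let the function (1.2) be areally mean $p$-valent, and let
$W(R)=\int_0^R(\nu(\rho,f)-p)\rho\,d\rho$, so that $W\le0$. For small $\rho$ we have $\nu(\rho,f)\ge p$, and $\nu(\rho,f)\ge p+1$ if $f$ has another zero. Hence $f$ has no other zero, and $W(R)=0$ for small $R$. Integration by parts gives
\[
\int_0^R(\nu(\rho,f)-p)\frac{d\rho}\rho=\frac{W(R)}{R^2}+2\int_0^R\frac{W(\rho)}{\rho^3}\,d\rho\le0 .
\]
The function $F(z)=z(f(z)/z^p)^{1/p}$ satisfies $\nu(R^p,f)=p\,\nu(R,F)$. Therefore $F\in\M$, and Theorem 2.1 with $\lambda=p$ yields the following.

\st{3.1. Corollary.} {\it Let $p\ge3$ and let $f(z)=z^p+b_{p+1}z^{p+1}+\dots$ be $p$-valent in $U$, or merely circumferentially or areally mean $p$-valent. Then
\[
|b_n|\le\binom{n+p-1}{2p-1},\qquad n>p .
\]
Equality holds for some $n$ only when $f(z)=z^p/(1-\eta z)^{2p}$, $|\eta|=1$.}

\st{3.2. Corollary.} {\it Under the hypotheses of Corollary 3.1, for all integers $j\ge0$, $q\ge1$ and all $0<r<1$,
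\[
\max_{|z|=r}|f^{(j)}(z)|\le(K^p)^{(j)}(r),\qquad
\int_{\T}|f^{(j)}(re^{i\theta})|^{2q}d\theta\le\int_{\T}|(K^p)^{(j)}(re^{i\theta})|^{2q}d\theta .
\]}

Indeed, majorization of coefficients is preserved by differentiation and multiplication, and the second inequality then follows from Parseval's formula.

The next statement applies to every valence. For univalent functions it was derived from de Branges' theorem by Andreev and Duren [AD].

\st{3.3. Corollary.} {\it If $F\in\M$ and $0<r<1$, then}
\[
\sum_{k=1}^\infty k|\gamma_k|^2r^{2k}\le\log\frac1{1-r^2}.
\]

\st{Proof.} Multiply (4.1) by $(1-r^2)^6r^{2m}$ and sum over $m$.

\st{3.4. Corollary.} {\it If $f(z)=\sum_{j\ge2}b_jz^j$, $b_2=1$, is areally mean $2$-valent, then
\[
\Bigl|\sum_{j=2}^n(n+1-j)b_j\Bigr|\le\binom{n+3}5,\qquad n\ge2,
\]
with equality for $f=K^2$.}

\st{Proof.} We have $f(z)z^{-2}(1-z)^{-2}=\exp(6\sum\tilde\gamma_kz^k)$, where $\tilde\gamma_k=(2\gamma_k+1/k)/3$. By convexity the numbers $\tilde\gamma_k$ satisfy (4.1). So (2.2) and (2.3) hold for them with $\tau=6$, and we take $m=n-2$.

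\section{Majorization principle for logarithmic coefficients}

\st{4.1. Theorem.} {\it For every $F\in\M$ and every $m\ge1$,}
\[
\sum_{k=1}^m\binom{m-k+5}{5}\Bigl(k|\gamma_k|^2-\frac1k\Bigr)\le0. \tag{4.1}
\]

We need four lemmas. The first two are forms of the classical area principle (cf.\ [Sp1], [H2]).

\st{4.2. Lemma.} {\it Let $F\in\M$ be regular and different from zero on $|z|=1$, and let $v(\theta)=\log|F(e^{i\theta})|$. Let $h\ge0$ be a continuous nonincreasing function on $\mathbf R$, integrable at $+\infty$, and let $G(t)=-\int_t^\infty h(T)\,dT$. Then $\int_{\T}G(v)\,d\arg F\le0$. Equivalently,}
\[
I(G(v),v)\le-\frac1{4\pi}\int_{\T}G(v)\,d\theta. \tag{4.2}
\]

\st{Proof.} The mean value of $1/(\zeta-w)$ over the circle $|w|=R$ is $1/\zeta$ for $|\zeta|>R$ and $0$ for $|\zeta|<R$. Averaging the argument principle over $|w|=e^T$, we get for almost all $T$
\[
\nu(e^T,F)=\frac1{2\pi}\int_{\{v>T\}}d\arg F=1-\frac1{2\pi}\int_{\{v\le T\}}d\arg F. \tag{4.3}
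\]
Let $H(T)$ be the integral (1.4) with $R=e^T$. Then $H\le0$, and $H(T)=0$ for $T\le\min v$. By (4.3) and Fubini's theorem,
\[
\frac1{2\pi}\int_{\T}G(v)\,d\arg F=\int_{\mathbf R}h\,dH
=\lim_{T\to\infty}\Bigl(h(T)H(T)-\int_{-\infty}^TH\,dh\Bigr)\le0 .
\]
Since $\hat v_k=\gamma_k$ and $d\arg F=(1+2\,\mathrm{Re}\sum k\gamma_ke^{ik\theta})\,d\theta$, this is (4.2).

\st{4.3. Lemma.} {\it If $F\in\M$, then $|\gamma_1|\le1$. Equality holds only when $F(z)=z/(1-\gamma_1z)^2$.}

\st{Proof.} Write $(z/F(z))^{1/2}=1+\sum_{n\ge1}q_nz^n$, so that $q_1=-\gamma_1$. Lemma 4.2, applied to $F_r$ with $h(T)=e^{-T}$, gives
\[
0\le\frac1{2\pi}\int_{\T}\frac{d\arg F_r}{|F_r|}=1-\sum_{n\ge1}(2n-1)|q_n|^2r^{2n}.
\]
Both assertions follow as $r\to1$.

\medskip
This proves (4.1) for $m=1$. From now on $m\ge2$ is fixed. Put $\sigma_k=\binom{m-k+5}5$ for $1\le k\le m$, $\sigma_k=0$ for $k>m$, and
\[
S(\theta)=\sum_k\sigma_k\sin k\theta,\qquad
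\ell(\theta)=2S(\theta)\tan\frac\theta2,\qquad
Q_c(\theta)=\frac c{y(\theta)}+S'(\theta).
\]
The function $\ell$ is a cosine polynomial with $\ell(0)=0$. It will serve as a Lagrange multiplier for the valence condition. Since $S'$ has mean value zero,
\[
\begin{aligned}
I_\sigma(a,b)&:=\sum_kk\sigma_k\,\mathrm{Re}\,\hat a_k\overline{\hat b_k}\\
&=-\frac1{8\pi^2}\iint_{\T^2}S'(x-x')(a(x)-a(x'))(b(x)-b(x'))\,dx\,dx'.
\end{aligned} \tag{4.4}
\]
We write $Q_c^\pm=\max(\pm Q_c,0)$. The following lemma is proved in Section 5.

\st{4.4. Lemma.} {\it {\rm(i)} The function $\ell$ is nondecreasing on $[0,\pi]$.

{\rm(ii)} For each $c\ge0$ the function $Q_c^+$ is nonincreasing on $(0,\pi]$.

{\rm(iii)} If $\alpha,\beta\in[0,\pi]$ and $c=\ell(\alpha)+\ell(\beta)$, then $Q_c(\theta)\ge0$ for $0<\theta\le\min(\alpha+\beta,\pi)$.}

\medskip
On the real sequence space $l^2$ define the bounded symmetric operator $\mathcal L$ by
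\[
\ell(\theta)\sum_{k\ge1}r_k\sin k\theta=\sum_{k\ge1}(\mathcal Lr)_k\sin k\theta ,
\]
and the bounded symmetric bilinear form
\[
\mathcal B(r,r')=\sum_{k\ge1}\frac1k\bigl[r_k(\mathcal Lr')_k+r'_k(\mathcal Lr)_k-\sigma_kr_kr'_k\bigr].
\]
For $0<t<1$ let
\[
g_t(\theta)=\sum_{k\ge1}t^k\sin k\theta=\frac{t\sin\theta}{(1-t)^2+t\,y(\theta)} .
\]
On $(0,\pi)$ we have $0<g_t\le\frac12\cot\frac\theta2$, and $g_t\to\frac12\cot\frac\theta2$ as $t\to1$. Consequently
\[
\ell g_t\to S\quad\mbox{in }L^2(\T),\qquad t\to1. \tag{4.5}
\]

\st{4.5. Lemma.} {\it $\mathcal B(r,r)\ge0$ for every $r\in l^2$.}

\st{Proof.} By continuity we may assume that $r$ has finite support. Put $s(\theta)=2\sum k^{-1}r_k\sin k\theta$ and
\[
J(a,b)=I(\ell a,b)+I(a,\ell b)-I_\sigma(a,b).
\]
The symmetry of $\mathcal L$ gives $\mathcal B(r,r)=J(s,s)$.

We use a ground state substitution (cf.\ [FS]). The function $\phi=s/g_t$ is smooth and even. Express $J(g_t\phi,g_t\phi)$ and $J(g_t,g_t\phi^2)$ by (1.5) and (4.4), and subtract. The terms containing values at $x$ only, or at $x'$ only, cancel. Since $g_t$ is odd, we obtain
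\[
\begin{aligned}
&J(s,s)-J(g_t,g_t\phi^2)\\
&\quad=\frac1{4\pi^2}\int_0^\pi\!\!\int_0^\pi[Q_c(x-x')-Q_c(x+x')]\,g_t(x)g_t(x')(\phi(x)-\phi(x'))^2\,dx\,dx',
\end{aligned}
\]
where $c=\ell(x)+\ell(x')$. Here
\[
|x-x'|\le\min(x+x',2\pi-x-x')\le\min(x+x',\pi),
\]
so the square bracket is nonnegative by Lemma 4.4 (ii), (iii). Thus $J(s,s)\ge J(g_t,\eta_t)$, where $\eta_t=s^2/g_t$.

The functions $\eta_t$ are sine polynomials of bounded degree, and they converge to a sine polynomial $\eta$ as $t\to1$. Both $I(\ell g_t,\eta_t)$ and $I_\sigma(g_t,\eta_t)$ tend to $I(S,\eta)$, the first by (4.5). Also $I(g_t,\ell\eta_t)\to\frac14(\ell\eta)'(0)=0$. Hence $J(g_t,\eta_t)\to0$, and the lemma follows.

\st{Proof of Theorem 4.1.} Replacing $F$ by $F_r$, we may assume that $F$ satisfies the hypotheses of Lemma 4.2. The function $v$ is real analytic and has mean value zero. We may suppose it nonconstant, since otherwise all $\gamma_k$ vanish.

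Let $T_0=\min v$, $T_1=\max v$, and let $2\alpha(T)$ be the measure of the set $\{v>T\}$. The function $\alpha$ is continuous and decreases strictly from $\pi$ to $0$ on $[T_0,T_1]$. Its inverse, extended as an even function on $\T$, is the symmetric decreasing rearrangement $v^*$ of $v$, and it is Lipschitz. By Lemma 4.4 (i), the function $h(T)=\ell(\alpha(T))$ is admissible in Lemma 4.2. With the corresponding $G$, put
\[
\mathcal E(u)=2I(G(u),u)-I_\sigma(u,u),\qquad u=v\mbox{ or }u=v^*.
\]

We first prove that
\[
\mathcal E(v)\ge\mathcal E(v^*). \tag{4.6}
\]
For $t'<t$ the integrals of $h(T)+h(T')$ and of $1$ over the triangle $t'\le T'<T<t$ equal $(G(t)-G(t'))(t-t')$ and $(t-t')^2/2$. So (1.5), (4.4) and Fubini's theorem give
\[
\mathcal E(u)=\frac1{2\pi^2}\iint_{T_0<T'<T<T_1}\Bigl(\int_{\{u>T\}}\int_{\{u\le T'\}}Q_{h(T)+h(T')}(x-x')\,dx'dx\Bigr)dT\,dT'.
\]
Fix $T'<T$, and let $\alpha=\alpha(T)$, $\beta=\alpha(T')$, $c=\ell(\alpha)+\ell(\beta)$. We compare the inner double integrals for $u=v$ and $u=v^*$, treating $Q_c^+$ and $Q_c^-$ separately.

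The sets $\{u>T\}$ and $\{u\le T'\}$ are at positive distance. So $Q_c^+$ may be replaced by $q=\min(Q_c^+,C)$ with a large constant $C$. By Lemma 4.4 (ii), inequality (1.6) applies to $q$ and the sets $\{v>T\}$, $\{v>T'\}$. Passing to the complement of the second set, we see that the integral of $Q_c^+$ for $v$ is at least that for $v^*$.

The integral of $Q_c^-$ for $v$ is at most $2\alpha\int_{\T}Q_c^-\,d\theta$. For $v^*$ it equals this number, because $Q_c^-(x-x')=0$ for $|x|<\alpha$, $|x'|<\beta$ by Lemma 4.4 (iii). This proves (4.6).

Now write $v^*=2\sum_{k\ge1}k^{-1}r_k\cos k\theta$, where $r\in l^2$. We have $(G(v^*))'=\ell\,(v^*)'$ almost everywhere, and $G(v^*(0))=0$. Therefore
\[
G(v^*)=2\sum_{k\ge1}\frac{(\mathcal Lr)_k}k(\cos k\theta-1),\qquad \mathcal E(v^*)=\mathcal B(r,r).
\]
Put $Z=\sum k^{-1}(\mathcal Lr)_k$. Since $v$ and $v^*$ are equimeasurable, (4.2) reads $I(G(v),v)\le Z$. Together with (4.6) this gives
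\[
\sum_kk\sigma_k|\gamma_k|^2=2I(G(v),v)-\mathcal E(v)\le2Z-\mathcal B(r,r). \tag{4.7}
\]
Finally, let $u^{(t)}=(t^k)_{k\ge1}$ and let $t\to1$. By (4.5), $\mathcal Lu^{(t)}\to(\sigma_k)$ in $l^2$. Also $(t^k/k)\to(1/k)$ in $l^2$. Hence $\mathcal B(r,u^{(t)})\to Z$ and $\mathcal B(u^{(t)},u^{(t)})\to\sum\sigma_k/k$. Lemma 4.5, applied to $r-u^{(t)}$, gives in the limit
\[
2Z-\mathcal B(r,r)\le\sum_k\frac{\sigma_k}k .
\]
With (4.7) this is (4.1). The theorem is proved.

\section{Properties of the kernel}

In this section we prove Lemma 4.4. Let $y=y(\theta)$ and
\[
D_y(w)=1-2w\cos\theta+w^2=(1-w)^2+wy,\qquad P_y(w)=\frac1{(1-w)^2D_y(w)} .
\]
From $\sum w^k\sin k\theta=w\sin\theta/D_y(w)$ and $\sigma_k=d_{m-k}(6)$ we get $\ell(\theta)=L(y)$, where
\[
L(y)=[w^m]\frac{wy}{(1-w)^6D_y(w)}=\sum_{j\ge1}(-1)^{j-1}c_jy^j. \tag{5.1}
\]
Here $c_j=\binom{N+j+2}{2j+5}$ and $N=m+3\ge5$. Differentiating $S=\frac12L(y)\cot\frac\theta2$, we find
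\[
Q_c(\theta)=\frac{c-M(y)}y,\qquad M(y):=-yS'(\theta)=L(y)-\Bigl(2-\frac y2\Bigr)yL'(y). \tag{5.2}
\]

\st{Proof of (i).} Put $\delta_j(\theta)=\sin(j\theta/2)/(j\sin(\theta/2))$, with $\delta_j(0)=1$. The generating function of Fej\'er's kernels gives
\[
P_y(w)=\frac1{1-w^2}\sum_{j\ge1}j^2\delta_j(\theta)^2w^{j-1}. \tag{5.3}
\]
So $P_y$ has nonnegative coefficients for $0\le y\le4$. (For this way of proving positivity see [A].) By (5.1),
\[
L(Y)-L(y)=(Y-y)\,[w^{m-1}]P_YP_y,\qquad L'(y)=[w^{m-1}]P_y^2, \tag{5.4}
\]
and (i) follows.

\st{Proof of (ii).} In view of (5.2) it suffices to prove two statements: $S'(\theta)$ is a nonincreasing function of $y$ when $N^2y\le33$, and $M'(y)\ge0$ when $N^2y\ge33$.

Let $N^2y\le33$. By (5.1) and (5.2), $S'(\theta)=\sum_{i\ge0}(-1)^ie_iy^i$, where $e_0=c_1$ and
\[
e_i=(2i+1)c_{i+1}+\frac i2\,c_i\ge(2i+1)c_{i+1},\qquad i\ge1 .
\]
We have
\[
c_{i+2}=\frac{N^2-(i+4)^2}{(2i+8)(2i+9)}\,c_{i+1},\qquad (2i+3)(i+4)\ge(i+1)(2i+9).
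\]
These give $e_{i+1}\le(2i+3)N^2c_{i+1}/((2i+8)(2i+9))$. Hence, for $i\ge1$,
\[
(i+1)e_{i+1}\,y\le\frac{(i+1)(2i+3)\,N^2y}{i(2i+1)(2i+8)(2i+9)}\;ie_i\le\frac{N^2y}{33}\,ie_i\le ie_i .
\]
So $-dS'/dy=\sum_{i\ge1}(-1)^{i-1}ie_iy^{i-1}$ is an alternating sum whose terms do not increase in modulus, and it is nonnegative.

Now let $N^2y\ge33$. Put
\[
\chi=\frac{\sin N\theta}{\sin\theta}=[w^{N-1}]\frac1{D_y(w)}=\sum_{j\ge0}(-1)^j\binom{N+j}{2j+1}y^j .
\]
Comparison with (5.1) shows that $L(y)=\binom{N+2}5-\binom{N+1}3y^{-1}+(N-\chi)y^{-2}$. Therefore
\[
M(y)=\binom{N+2}5-\binom{N+1}3\frac{6-y}{2y}+\frac{N(5-y)+N\cos N\theta-3\cot\frac\theta2\,\sin N\theta}{y^2}.
\]
Differentiating, with $dy=2\sin\theta\,d\theta$, we obtain
\[
y^3M'(y)=(N-\chi)\kappa+5N(1-\cos N\theta)-\frac52\,y\chi,\qquad \kappa=\frac{(N^2+1)y}2-15. \tag{5.5}
\]

If $\theta\le\pi/2$, then $\sin^2\theta\ge y/2>16/N^2$, so that $\chi<N/4$. Also $15\le5N^2y/11$, so that $\kappa\ge y$. Hence (5.5) is nonnegative.

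If $\theta\ge\pi/2$, then $y\ge2$ and $\kappa\ge13y-15\ge11y/2$. So (5.5) is nonnegative when $\chi\le N/2$. Suppose that $\chi>N/2$, and put $t=\pi-\theta$. Then $\sin t<2/N$, whence $t<\pi/N$, $y>3$ and $\kappa>16$. As $\chi=(-1)^{N-1}\sin Nt/\sin t$ is positive, $N$ is odd and $\cos N\theta=-\cos Nt$. Let $j$ run through $-(N-1),-(N-3),\dots,N-1$. Since $(1-\cos x)/x^2$ decreases on $(0,\pi]$,
\[
N-\chi=\sum_j(1-\cos jt)\ge\sum_j\frac{j^2}{N^2}(1-\cos Nt)\ge\frac{8N}{25}(1-\cos Nt).
\]
The first two terms in (5.5) therefore add up to at least
\[
5N(1-\cos Nt)+5N(1+\cos Nt)=10N\ge\frac52\,y\chi .
\]
This proves (ii).

\st{Proof of (iii).} By (i) we may decrease $\alpha$ and $\beta$. So we assume that $\alpha+\beta=\theta$ and $\alpha\le\beta$. Put
\[
A=y(\alpha),\quad B=y(\beta),\quad Y=y(\theta),\quad s=\cos\frac\theta2,\quad \mu=2s^2,\quad \xi=\sqrt{AB}.
\]
Then $\mu=2-Y/2$, and the law of cosines gives
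\[
Y=A+B+2s\xi. \tag{5.6}
\]
Let $W(\varphi)=[w^{m-1}]P_YP_{y(\varphi)}$. By (5.3), $W(\varphi)=\sum_{j=1}^m\omega_j\delta_j(\varphi)^2$, where the numbers $\omega_j\ge0$ do not depend on $\varphi$. By (5.2), (5.4) and $L(0)=0$,
\[
\begin{aligned}
YQ_c(\theta)&=L(A)+L(B)-M(Y)\\
&=YW(0)+\mu YW(\theta)-(Y-A)W(\alpha)-(Y-B)W(\beta)=\sum_j\omega_jZ_j .
\end{aligned}
\]
Here, with $a=\delta_j(\alpha)$, $b=\delta_j(\beta)$, $e=\delta_j(\theta)$,
\[
Z_j=Y(1+\mu e^2)-(Y-A)a^2-(Y-B)b^2 .
\]
The function $\delta_j$ is an average of exponentials, so it is positive definite on $\mathbf R$. Its Gram determinant at the points $0,\alpha,\theta$ is nonnegative, that is,
\[
1+2abe\ge a^2+b^2+e^2. \tag{5.7}
\]

{\it Case $s\ge1/2$.} By (5.6), $Y\le(1+s)(A+B)\le(1+\mu)(A+B)$. Using (5.7) and $|a|,|b|\le1$, we get
\[
Z_j\ge Y\bigl[(1+\mu)e^2-2abe\bigr]+Aa^2+Bb^2\ge a^2b^2\Bigl(A+B-\frac Y{1+\mu}\Bigr)\ge0 .
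\]

{\it Case $s<1/2$.} Now $Y>3$ and $B>1$. By (5.7), $|b|\le|e|+\sqrt{1-a^2}$. The Cauchy--Schwarz inequality gives
\[
\mu Ye^2+\frac Y2(1-a^2)\ge\Theta b^2,\qquad \Theta=\frac{\mu Y}{1+2\mu}=\frac{8s^2(1-s^2)}{1+4s^2}.
\]
Since $A\le Y/2$ by (5.6), it follows that
\[
Z_j\ge A-(Y-B-\Theta)b^2=A-(A+2s\xi-\Theta)b^2 .
\]
We claim that $2s\xi-\xi^2/4\le\Theta$. If $s\le1/3$, the left side is at most $4s^2\le\Theta$. If $1/3\le s<1/2$, then (5.6) gives $\xi\le2(1-s)\le4s$. So the left side is at most $(1-s)(5s-1)$, and
\[
\Theta-(1-s)(5s-1)=\frac{(1-s)(1-2s)(1-3s+6s^2)}{1+4s^2}\ge0 .
\]
The claim gives $Z_j\ge A[1-(1+B/4)b^2]$. It therefore remains to show that
\[
W(0)-W(\beta)\ge\frac B4\,W(\beta). \tag{5.8}
\]

Let $u_n$, $R_n$, $V_n$ be the coefficients of $P_B$, $R=P_B/(1-w)^2$ and $V=P_YP_B$. They are all nonnegative, and $W(\beta)=V_{m-1}$. Since $P_0-P_B=BwR$ and $P_Y(0)=1$,
\[
W(0)-W(\beta)=B\,[w^{m-2}]P_YR\ge BR_{m-2}.
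\]
So (5.8) follows if $V_n\le4R_{n-1}$ for all $n\ge1$. For $n=1$ we have $V_1=8-Y-B<4=4R_0$. Let $n\ge2$. The relations $D_YV=R$ and $D_BP_B=(1-w)^{-2}$ give
\[
V_n\le R_n,\qquad u_n\le n+1+2u_{n-1}.
\]
The formula $R_n=\sum_{i\le n}(n+1-i)u_i$ gives $R_n\le2R_{n-1}+u_n$ and $R_{n-1}\ge n+u_{n-1}$. Hence $u_n\le2R_{n-1}$ and $V_n\le4R_{n-1}$. This proves (5.8), and with it Lemma 4.4.

\section{An example}

\st{6.1. Theorem.} {\it For every $\lambda\in(0,3)$ there is $F\in\M$ such that the coefficient $a_2$ of $(F(z)/z)^\lambda$ exceeds $d_2(2\lambda)$.}

\st{Proof.} The set of $\theta\in(0,\pi)$ for which $\lambda-1+2\cos\theta<0$ is a nonempty open interval. Choose a smooth function $q\ge0$, $q\not\equiv0$, with compact support in this interval. For $\eta>0$ put
\[
\psi(\theta)=q'(\theta)\tan\frac\theta2-\eta\sin\theta=\sum_{k\ge1}p_k\sin k\theta,\qquad 0\le\theta\le\pi,
\]
and $\Psi(z)=\sum p_kz^k$. The function $\Psi$ is smooth in the closed disk. Integration by parts gives
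\[
2\lambda p_1+p_2=-\frac4\pi\int_0^\pi q(\theta)(\lambda-1+2\cos\theta)\sin\theta\,d\theta-2\lambda\eta .
\]
We fix $\eta$ so small that this number is positive. Let $F=Ke^{\varepsilon\Psi}$. For small $\varepsilon>0$,
\[
a_2=d_2(2\lambda)+\varepsilon\lambda(2\lambda p_1+p_2)+O(\varepsilon^2)>d_2(2\lambda).
\]

It remains to check (1.4). The function $v(\theta)=\log|F(e^{i\theta})|$ is even, and
\[
-v'(\theta)=\cot\frac\theta2+O(\varepsilon\sin\theta)>0,\qquad 0<\theta<\pi .
\]
Apply (4.3) in the disk with a small neighborhood of the pole $z=1$ removed. Since $\arg K$ is constant on the unit circle, we find that $\nu(\rho,F)=1$ for $\rho<e^{v(\pi)}$, and that $\nu(e^{v(\alpha)},F)=1+\varepsilon\psi(\alpha)/\pi$ for $0<\alpha<\pi$. Also $\psi(\theta)=O(\sin\theta)$. So the integral (1.4) with $R=e^{v(\alpha)}$ equals
\[
-\frac\varepsilon\pi\int_\alpha^\pi\psi v'\,d\theta=
\frac\varepsilon\pi\Bigl[-q(\alpha)-\eta\int_\alpha^\pi(1+\cos\theta)\,d\theta+O\Bigl(\varepsilon\int_\alpha^\pi\sin^2\theta\,d\theta\Bigr)\Bigr].
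\]
As $\sin^2\theta\le2(1+\cos\theta)$, this is negative for all $\alpha\in(0,\pi)$ when $\varepsilon$ is small. The theorem is proved.

\st{6.2. Remark.} By (2.3), the same example shows that the weights $d_{m-k}(6)$ in Theorem 4.1 cannot be replaced by $d_{m-k}(\tau)$ with $0<\tau<6$. It is not a counterexample to Goodman's conjecture. It shows that a proof of (1.3) for $p=2$ must use more than condition (1.4).

\section{Open problems}

\st{7.1.} Prove (1.3) for $p=2$. It would suffice to prove Theorem 4.1 with the weights $d_{m-k}(4)$ for circumferentially mean univalent functions.

\st{7.2.} Decide whether Milin's inequality, which has the weights $d_{m-k}(2)$, holds for circumferentially mean univalent functions.

\st{7.3.} Extend the rearrangement argument of Section 4 to $p$-valent functions with zeros away from the origin, as the general conjecture (1.1) requires.

\bigskip
\noindent{\large\bf References}

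\medskip\small

\noindent[AD] \textsc{V.~V.~Andreev and P.~L.~Duren}: {\it Inequalities for logarithmic coefficients of univalent functions and their derivatives}, Indiana Univ. Math. J. {\bf37} (1988), 721--733.

\noindent[A] \textsc{R.~Askey}: {\it Orthogonal polynomials and special functions}, SIAM, Philadelphia, 1975.

\noindent[B] \textsc{A.~Baernstein II}: {\it Integral means, univalent functions and circular symmetrization}, Acta Math. {\bf133} (1974), 139--169.

\noindent[BT] \textsc{A.~Baernstein II and B.~A.~Taylor}: {\it Spherical rearrangements, subharmonic functions, and $*$-functions in $n$-space}, Duke Math. J. {\bf43} (1976), 245--268.

\noindent[dB] \textsc{L.~de Branges}: {\it A proof of the Bieberbach conjecture}, Acta Math. {\bf154} (1985), 137--152.

\noindent[DV] \textsc{V.~N.~Dubinin and M.~Vuorinen}: {\it Robin functions and distortion theorems for regular mappings}, arXiv:math/0702262.

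\noindent[FS] \textsc{R.~L.~Frank and R.~Seiringer}: {\it Non-linear ground state representations and sharp Hardy inequalities}, J. Funct. Anal. {\bf255} (2008), 3407--3430.

\noindent[G1] \textsc{A.~W.~Goodman}: {\it On some determinants related to $p$-valent functions}, Trans. Amer. Math. Soc. {\bf63} (1948), 175--192.

\noindent[G2] \textsc{A.~W.~Goodman}: {\it Open problems on univalent and multivalent functions}, Bull. Amer. Math. Soc. {\bf74} (1968), 1035--1050.

\noindent[GR] \textsc{A.~W.~Goodman and M.~S.~Robertson}: {\it A class of multivalent functions}, Trans. Amer. Math. Soc. {\bf70} (1951), 127--136.

\noindent[H1] \textsc{W.~K.~Hayman}: {\it The asymptotic behaviour of $p$-valent functions}, Proc. London Math. Soc. (3) {\bf5} (1955), 257--284.

\noindent[H2] \textsc{W.~K.~Hayman}: {\it Multivalent functions}, Second ed., Cambridge Univ. Press, Cambridge, 1994.

\noindent[HH] \textsc{W.~K.~Hayman and J.~A.~Hummel}: {\it Coefficients of powers of univalent functions}, Complex Variables Theory Appl. {\bf7} (1986), 51--70.

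\noindent[HL] \textsc{W.~K.~Hayman and E.~F.~Lingham}: {\it Research problems in function theory}, Springer, 2019; arXiv:1809.07200.

\noindent[J] \textsc{J.~A.~Jenkins}: {\it On circumferentially mean $p$-valent functions}, Trans. Amer. Math. Soc. {\bf79} (1955), 423--428.

\noindent[Le] \textsc{R.~J.~Leach}: {\it Coefficient estimates for certain multivalent functions}, Pacific J. Math. {\bf74} (1978), 133--142.

\noindent[LS] \textsc{A.~Lyzzaik and D.~Styer}: {\it Goodman's conjecture and the coefficients of univalent functions}, Proc. Amer. Math. Soc. {\bf69} (1978), 111--114.

\noindent[M] \textsc{I.~M.~Milin}: {\it Univalent functions and orthonormal systems}, Amer. Math. Soc., Providence, 1977.

\noindent[Sp1] \textsc{D.~C.~Spencer}: {\it On finitely mean valent functions. II}, Trans. Amer. Math. Soc. {\bf48} (1940), 418--435.

\noindent[Sp2] \textsc{D.~C.~Spencer}: {\it On mean one-valent functions}, Ann. of Math. (2) {\bf42} (1941), 614--633.

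\noindent[T] \textsc{P.~G.~Todorov}: {\it On the coefficients of $p$-valent functions which are polynomials of univalent functions}, Proc. Amer. Math. Soc. {\bf97} (1986), 605--608.

\end{document}
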